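\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmL}{Theorem}\renewcommand{\thethmL}{\Alph{thmL}}
\newtheorem{corL}{Corollary}\renewcommand{\thecorL}{\Alph{corL}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\F}{\mathbb F}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\loss}{loss}

\title{Lattice kissing numbers with a quasi-polylogarithmic loss in the exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of shortest vectors of lattices in large dimension. For every large $n$ we construct a lattice in $\R^n$ whose kissing number is at least $\exp\big(n/\exp(C(\log\log n)^8)\big)$, where $C$ is an absolute constant. This improves on the bound $\exp((2-o(1))\sqrt n)$ of Laarhoven and Kominers. The shortest vectors that we count have coordinates $0$ and $1$, and the same lattice works for every norm $\ell_q$ with $1\le q<\infty$. Each of these vectors encodes a polynomial over a finite field, cut into small overlapping pieces which are stored in common tables.
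\end{abstract}

\section{Introduction and main results}

Since the work of Barnes and Wall \cite{BW}, polynomials over finite fields have been a source of lattices with a large minimum. Here we use them to obtain lattices whose minimum is attained very often.

The \emph{kissing number} of a lattice is the number of its shortest non-zero vectors. Let $\tau_n$ be its maximum over lattices in the Euclidean space $\R^n$. It is a long-standing question whether $\tau_n$ grows exponentially. The analogous statement for binary linear codes is true \cite{ABV}, and for lattices it would have consequences for the shortest vector problem \cite{AS}.

For some sixty years the best lower bound was $\exp(c(\log n)^2)$, given by the Barnes--Wall lattices \cite{Leech}. Exponential bounds announced by Vl\u{a}du\c{t} were found to be invalid in \cite{BGS}. In 2026, Laarhoven and Kominers \cite{LK} and, independently, Bennett, Hhan, Li and Stephens-Davidowitz \cite{BHLS} reached $\exp(c\sqrt n)$. The second paper also gives an exponential bound for the norms $\ell_q$ with $q>2$, by a method that fails for $q\le2$.

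Our main result is combinatorial. The \emph{weight} $\|v\|_0$ of a vector is the number of its non-zero coordinates.

\begin{thmL}\label{thmA}
There is an absolute constant $C$ such that, for every sufficiently large $n$, there are an integer $w\ge1$ and a set $\Omega\subset\{0,1\}^n$ of vectors of weight $w$ with the following properties.
\begin{enumerate}
\item $\log|\Omega|\ge n/\exp\big(C(\log\log n)^8\big)$.
\item Every non-zero vector $\sum_{v\in\Omega}c_vv$ with $c_v\in\Z$ and $\sum_v c_v=0$ has weight greater than $3w/2$.
\end{enumerate}
\end{thmL}

The elements of $\Omega$ are then shortest vectors of the lattice that they generate.

\begin{corL}\label{corA}
For every sufficiently large $n$ we have
\[
\tau_n\ \ge\ \exp\left(\frac{n}{\exp\big(C(\log\log n)^8\big)}\right).
\]
Moreover, a single full-rank lattice $L\subset\Z^n$ has at least this many shortest vectors for every norm $\ell_q$ with $1\le q<\infty$.
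\end{corL}

The table below compares the bounds.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{ll}
\hline
Source & Bound on $\log\tau_n$\\ \hline
Barnes--Wall lattices \cite{BW,Leech} & $\ge c(\log n)^2$\\
Bennett--Hhan--Li--Stephens-Davidowitz \cite{BHLS} & $\ge(1-o(1))\sqrt n$\\
Laarhoven--Kominers \cite{LK} & $\ge(2-o(1))\sqrt n$\\
Corollary \ref{corA} & $\ge n/\exp(C(\log\log n)^8)$\\
Kabatiansky--Levenshtein \cite{KL} & $\le(0.401\log 2+o(1))\,n$\\ \hline
\end{tabular}
\end{center}
The ratio between the upper and lower bounds on $\log\tau_n$ thus drops from the order of $\sqrt n$ to a quasi-polynomial in $\log n$. In particular it is eventually smaller than $\exp((\log n)^\varepsilon)$ for every $\varepsilon>0$. We do not prove that $\tau_n$ is exponential, and that question remains open.

\subsection{Outline of the proofs}

Theorem \ref{thmA} is proved in section \ref{secA}. We start from a space of polynomials of dimension $N$ and cut each polynomial into roughly $N$ small overlapping pieces. A formal integer combination of polynomials gives a formal combination of values for each piece. Proposition \ref{cut} is a converse: combinations of values that have few terms and agree on the overlaps come from a combination of few polynomials. If that combination is non-zero, it is visible in almost every piece.

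A vector of weight about $N$ can be concentrated in a single piece. To apply this converse directly we would need about $N$ coordinates per piece, hence dimension about $N^2$. Instead, all the pieces share a small number of tables, each with roughly $N$ entries. Proposition \ref{compress} shows that sparse contents of these tables can still be decoded. Finally, a pigeonhole argument removes the few pieces that fall on the same entry.

Both propositions are proved by recursion from one gluing statement, lemma \ref{glue}. Corollary \ref{corA} is deduced in section \ref{secCor}.

Several ideas come from earlier work. Tables of signed integers with matching projections are the super-assignments of Dinur, Kindler, Raz and Safra \cite{DKRS}. The work closest in method is that of Hair and Sahai \cite{HS} on the hardness of the shortest vector problem. They use the expanders of Kalev and Ta-Shma \cite{KT} to follow individual entries from one table to another, and they also replace large tables by smaller ones. Lemma \ref{jets} and the matching step of lemma \ref{glue} adapt their arguments. The splitting of variables in subsection \ref{subcut} follows Ben-Sasson and Sudan \cite{BS}, and the comparison of slices follows \cite{RS,Vid}. We use three results without proof: theorems \ref{KT} and \ref{RRV} below, and Linnik's theorem.

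\section{Proof of theorem A}\label{secA}

All implied constants are absolute.

\subsection{Sparse functions and lossless maps}

For a finite set $X$, let $\Z[X]$ be the group of functions $X\to\Z$, and let $\delta_x$ be the indicator function of $x$. A map $\phi:X\to X'$ induces the \emph{push-forward} $\phi_*:\Z[X]\to\Z[X']$, with $\phi_*\delta_x=\delta_{\phi(x)}$. It preserves the sum of the values and does not increase the weight.

\begin{df}
For $Y\subset X$, set $\loss(\phi,Y):=|Y|-|\phi(Y)|$. A random map $\phi$ on $X$ is \emph{$(S,\varepsilon)$-lossless} if $\E\loss(\phi,Y)\le\varepsilon|Y|$ whenever $|Y|\le S$. A finite list of maps is given the uniform distribution.
\end{df}

We have $\loss(\psi\circ\phi,Y)=\loss(\phi,Y)+\loss(\psi,\phi(Y))$, so the errors $\varepsilon$ add up under composition. At most $2\loss(\phi,Y)$ elements of $Y$ share their image with another element of $Y$. Taking for $Y$ the support of a function gives the following.

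\begin{lem}\label{sep}
If $\phi$ is $(S,\varepsilon)$-lossless and $\|F\|_0\le S$, then $\E\|\phi_*F\|_0\ge(1-2\varepsilon)\|F\|_0$. In particular, if $\varepsilon<1/2$ and $\phi_*F$ is always zero, then $F=0$.
\end{lem}

\subsection{Two lossless families}

Let $p$ be a prime and let $P_d\subset\F_p[x]$ be the space of polynomials of degree less than $d$. Given an integer $s$, the \emph{jet} of $f$ at $a\in\F_p$ is $j_af:=f\bmod(x-a)^s$. We use the same notation for polynomials with coefficients in a finite vector space $U$. The expansion theorem of \cite{KT} can be written as follows.

\begin{thm}[Kalev--Ta-Shma]\label{KT}
If $15\le s\le d\le p$, then every $Y\subset P_d$ satisfies
\[
\sum_{a\in\F_p}\loss(j_a,Y)\le\frac{d(s+1)}2\,(p|Y|)^{1/(s+1)}\,|Y|.
\]
\end{thm}

\begin{lem}\label{jets}
Let $15\le s\le d\le p$, and let $Y\subset U\otimes P_d$ be non-empty with $p|Y|\le2^s$. Then
\[
\sum_{a\in\F_p}\loss(j_a,Y)\le4sd\,|Y|\log_2|Y|\le4s^2d\,|Y|.
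\]
\end{lem}

\begin{proof}
For a non-empty $Z\subset P_d$ with $p|Z|\le2^s$, theorem \ref{KT} bounds the total loss by $2sd|Z|$. A singleton has no loss, so the total loss is also at most $4sd(|Z|-1)$.

We use induction on $\dim U$. Split $Y$ into sets $Y_f$ according to the first component $f\in P_d$, and put $Z_t:=\{f:|Y_f|\ge t\}$. Among the $f$ with a given jet at $a$, keep one with $|Y_f|$ maximal. The sets $Y_f$ that are kept have disjoint images, and the others have total size $\sum_{t\ge1}\loss(j_a,Z_t)$. Hence
\[
\loss(j_a,Y)\le\sum_f\loss(j_a,Y_f)+\sum_{t\ge1}\loss(j_a,Z_t).
\]
Summing over $a$, we get at most
\[
4sd\Big(\sum_f|Y_f|\log_2|Y_f|+|Y|-\max_f|Y_f|\Big).
\]
Every $Y_f$ other than a largest one has size at most $|Y|/2$. So the bracket is at most $|Y|\log_2|Y|$.
\end{proof}

The second family comes from the extractors of \cite{RRV}; see \cite{CDS} for their linear form.

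\begin{thm}[Raz--Reingold--Vadhan]\label{RRV}
Let $0\le k\le n$ and $0<\varepsilon<1/2$. There is a list of $2^\gamma$ linear maps $\F_2^n\to\F_2^m$, with $\gamma=O(\log^3(n/\varepsilon))$ and $m\ge k-O(\log^3(n/\varepsilon))$, with the following property. If $|Y|\ge2^k$, the image of the uniform distribution on $Y$ is, on average over the list, within total variation distance $\varepsilon$ of the uniform distribution.
\end{thm}

From now on we set $\varepsilon_0:=10^{-5}$.

\begin{lem}\label{cond}
For $h\ge2$ there is a positive integer $\Gamma=\Gamma(h)=O(\log^3h)$ with the following property. If $t\ge0$ and $t+\Gamma\le n\le h$, there is a $(2^t,\varepsilon_0)$-lossless list of $2^\Gamma$ surjective linear maps $\F_2^n\to\F_2^{t+\Gamma}$.
\end{lem}

\begin{proof}
We may assume $t\ge1$. First let $Y\subset\F_2^{2h}$ satisfy $2^{t-1}<|Y|\le2^t$, and apply theorem \ref{RRV} with $k=t-1$ and $\varepsilon=\varepsilon_0/3$. On average, a proportion at most $2\varepsilon$ of $Y$ lies in fibres of size larger than $2^{t+1-m}$.

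Now view a vector as a polynomial of degree less than $2h$ over $\F_{2^b}$, and append to its image its value at a random point. Two distinct vectors receive the same value with probability at most $2h/2^b$. For some $b=O(\log^3h)$, an element of a fibre of size at most $2^{t+1-m}$ is then separated from the rest of its fibre with probability at least $1-\varepsilon$. So the expected loss is at most $\varepsilon_0|Y|$.

Next let $Y\subset\F_2^n$ be any non-empty set with $|Y|\le2^t$. Choose $Z\subset\F_2^h$ such that $2^{t-1}<|Y||Z|\le2^t$. By linearity, the loss of $Y\times Z$ is at least $|Z|$ times the loss of $Y\times\{0\}$. So the restrictions of our maps to $\F_2^n$ are $(2^t,\varepsilon_0)$-lossless. Their rank is at most $t+O(\log^3h)$. Shrinking the kernels and repeating the list gives the exact parameters.
\end{proof}

\subsection{A gluing lemma}

Let $V$ be a finite vector space and $(K_a)_{a\in A}$ a finite family of subspaces. Write $V_a$, $V_{ab}$ and $V_{abc}$ for the quotients of $V$ by $K_a$, $K_a+K_b$ and $K_a+K_b+K_c$. Let $\pi_a:V\to V_a$ be the projection. Elements of $V_a$ and $V_b$ are \emph{compatible} if they have the same image in $V_{ab}$.

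Let $(a,b,c)$ be a random triple in $A^3$. We assume that its distribution is invariant under permutations, and that $a$ takes every value in $A$ with positive probability.

\begin{lem}\label{glue}
Assume that the following hold for each fixed $a$, when $(b,c)$ is drawn conditionally on $a$.
\begin{enumerate}
\item[(i)] The map $V_a\to V_{abc}$ is $(4S,10^{-4})$-lossless.
\item[(ii)] Let elements $y_b\in V_b$ be given for some indices $b$. Suppose that $y_a,y_b,y_c$ are defined and pairwise compatible with probability at least $1-10^{-3}$. Then some $x\in V$ satisfies $\pi_b(x)=y_b$ for a set of indices $b$ of unconditional probability at least $2/3$.
\end{enumerate}
Let $F_a\in\Z[V_a]$ have weight at most $S$ for all $a$. Suppose that $F_a$ and $F_b$ have the same push-forward to $V_{ab}$ whenever $(a,b)$ has positive probability. Then there is $F\in\Z[V]$ of weight at most $3S$ such that $\pi_{a*}F=F_a$ for every $a$.
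\end{lem}

\begin{proof}
Consider first a non-zero family $(F_a)$ with the same agreement property, whose supports $Y_a$ have size at most $4S$.

Given a triple, call $y\in Y_a$ \emph{good} if each of $Y_a,Y_b,Y_c$ has at most one element above the image of $y$ in $V_{abc}$. Let $l_a,l_b,l_c$ be the losses of these three sets in $V_{abc}$. At most $2l_a+l_b+l_c$ elements of $Y_a$ are not good. By (i) and symmetry, this number has mean at most $4\cdot10^{-4}\,\E|Y_a|$. So we can fix $a$ and $y\in Y_a$ such that $y$ is good with conditional probability at least $1-10^{-3}$.

Define $y_b$ when $Y_b$ has exactly one element compatible with $y$ and $F_b$ takes the value $F_a(y)$ there; let $y_b$ be that element. Thus $y_a=y$.

Suppose that $y$ is good for $(a,b,c)$. The push-forward of $F_a$ to $V_{ab}$ takes the non-zero value $F_a(y)$ at the image of $y$. So $Y_b$ has an element compatible with $y$. This element is unique because $y$ is good, and so it carries the value $F_a(y)$. Hence $y_b$ is defined, and so is $y_c$. The same argument gives an element of $Y_c$ compatible with $y_b$. It has the same image as $y$ in $V_{abc}$, so it equals $y_c$.

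Therefore (ii) applies and gives a point $x$. Subtract $F_a(y)\,\delta_{\pi_b(x)}$ from each $F_b$. Agreement is preserved and no weight increases by more than $1$. With probability at least $2/3$ the weight decreases by $1$, so the mean weight drops by at least $1/3$.

Starting from weights at most $S$, we can therefore perform this step at most $3S$ times, and the weights stay at most $4S$ throughout. The process can only stop at the zero family. The sum of the subtracted multiples of the $\delta_x$ is the required $F$.
\end{proof}

\subsection{Cutting a polynomial into small pieces}\label{subcut}

Let $\pi_\nu:V\to V_\nu$ be linear maps indexed by a finite set $\mathcal I$, whose elements we call \emph{leaves}. A \emph{link} consists of two distinct leaves $\nu_+,\nu_-$ and linear maps $\lambda_\pm$ from $V_{\nu_\pm}$ to a common space, such that $\lambda_+\pi_{\nu_+}=\lambda_-\pi_{\nu_-}$. The pairs $(\nu_\pm,\lambda_\pm)$ are its \emph{ends}, and they have signs $\pm1$. Given a set of links, a family $F_\nu\in\Z[V_\nu]$ is \emph{balanced} if $\lambda_{+*}F_{\nu_+}=\lambda_{-*}F_{\nu_-}$ for each link.

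\begin{prop}\label{cut}
Let $N$ be a sufficiently large power of $8$. There are a prime $p$, linear maps $\pi_\nu$ on $V=\F_p^N$ and a set of links, with $|\mathcal I|\le N\exp(O((\log\log N)^3))$, such that the following hold.
\begin{enumerate}
\item[(a)] Every balanced family with all weights at most $N^2$ has the form $F_\nu=\pi_{\nu*}E$, where $E\in\Z[V]$ has weight at most $N^3$.
\item[(b)] If $E\in\Z[V]$ is non-zero and has weight at most $N^3$, then $\pi_{\nu*}E\ne0$ for at least $0.99|\mathcal I|$ leaves.
\item[(c)] With suitable binary encodings, a Boolean circuit of size $\exp(O((\log\log N)^2))$ does the following. It decides whether its input encodes a pair $(\nu,y)$ with $y\in V_\nu$. If so, it lists the name of the link, the sign and the value $\lambda(y)$ for every end $(\nu,\lambda)$ at $\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: parameters.} Write $N=d^3$. By Linnik's theorem there is a prime $p\equiv1\pmod{d^2}$ with $p\le N^{O(1)}$. Let $s$ be the least power of $2$ with $2^s\ge pN^3$. Put $J:=\lceil10\log\log_2N\rceil$, and let $\Lambda$ be the least power of $2$ with $\Lambda\ge10^6s^2J^{J+1}$. Then $s=O(\log N)$ and $\log\Lambda=O((\log\log N)^2)$. We may assume $s^2\le\Lambda\le d$. Let $\mu_m\subset\F_p^\times$ denote the subgroup of order $m$.

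\medskip\noindent\textbf{Step 2: a tree.} Each node $\nu$ of our tree has a space
\[
V_\nu=U\otimes P_{d_1}\otimes P_{d_2}\otimes P_{d_3}
\]
of polynomials in three variables, where the $d_i\ge s$ are powers of $2$. It also has sets $A_i\subset\mu_{d^2}$, each a union of cosets of $\mu_{d_i}$. The points of $A_1\times A_2\times A_3$ are its \emph{marked points}. The jet at a point is obtained by taking the jet in each variable. At the root we have $U=\F_p$, $d_i=d$ and $A_i=\emptyset$; its space is $V$.

A node is a leaf if all its $d_i$ are less than $s^2$. Otherwise, number the variables so that $d_1$ is largest. Write $d_1=ee'$ with $e'\in\{e,2e\}$. Each $f\in V_\nu$ has a unique expression
\[
f(x_1,x_2,x_3)=\tilde f(x_1,x_2,x_3,x_1^e),\qquad
\tilde f\in U\otimes P_{e_1}\otimes P_{e_2}\otimes P_{e_3}\otimes P_{e_4},
\]
where $(e_1,e_2,e_3,e_4):=(e,d_2,d_3,e')$. Put $T_i:=\mu_{\Lambda e_i}$. Put $B_i:=T_i$ for $i\le3$, and $B_4:=T_4\cup\{x^e:x\in A_1\}$.

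The children of $\nu$ are the pairs $(i,a)$ with $a\in B_i$; we call $i$ the \emph{direction}. The map to the child $(i,a)$ takes the jet of $\tilde f$ at $x_i=a$. Since $e_i\ge s$, it maps onto the space of polynomials in the other three variables with coefficients in $U\otimes\F_p^s$. The marked sets of the child are the three relevant sets among
\[
T_1,\qquad T_2\cup A_2,\qquad T_3\cup A_3,\qquad B_4.
\]
For the child $(4,a)$ we add to $T_1$ the set $\{x\in A_1:x^e=a\}$, which is empty or a coset of $\mu_e$. Composing the maps along the tree defines the $\pi_\nu$.

The binary logarithms of the degree bounds satisfy $\max\le2\min+1$, and splitting a largest one preserves this. So each $\log_2e_i$ is at least a tenth of $\sum_i\log_2e_i$, and the tree has height at most $J$. At depth $j$ a marked set consists of at most $j\Lambda$ cosets. Hence
\begin{equation}\label{Bi}
\Lambda e_i\le|B_i|\le J\Lambda e_i.
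\end{equation}
The sum of the products $d_1d_2d_3$ over the children of a node is thus at most $4J\Lambda$ times this product for the node. So $|\mathcal I|\le(4J\Lambda)^JN$, as claimed.

By lemma \ref{jets}, the jet in the variable $x_i$ at a uniform point of $T_i$, or of $B_i$, is
\begin{equation}\label{ll}
(N^3,\ 4s^2/\Lambda)\text{-lossless},
\end{equation}
whatever the space of coefficients.

\medskip\noindent\textbf{Step 3: the links.} Let $z$ be a marked point of a node that is not a leaf. It is also a marked point of the child $(4,z_1^e)$. The jet of $f$ at $z$ is a linear function of the jet at $z$ of its image in that child, because $(x_1-z_1)^s$ divides $(x_1^e-z_1^e)^s$. Repeating this, we reach a leaf through which the jet at $z$ factors. We call this leaf the \emph{carrier} of $z$. A leaf is the carrier of its own marked points.

Now take a node that is not a leaf, a point $z\in B_1\times\dots\times B_4$ and two directions $i<j$. The jet of $\tilde f$ at $z$ is the jet at a marked point of the child $(i,z_i)$. It is also the jet at a marked point of the child $(j,z_j)$. The two carriers, with their maps to this space of jets, form a link. These are all our links.

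\medskip\noindent\textbf{Step 4: proof of (a).} We go up the tree. Suppose that each child of $\nu$ has a function of weight at most $S\le3^JN^2$ that pushes forward to the given functions on the leaves below it. We construct such a function of weight at most $3S$ on $V_\nu$. This suffices, since $4\cdot3^JN^2\le N^3$.

We apply lemma \ref{glue} to the children $(i,a)$ with $a\in T_i$. The random triple has three distinct uniform directions and independent uniform values $a$. Condition (i) follows by using \eqref{ll} twice.

Take two of these children in different directions. By the links, their functions have the same push-forward to the jets at every point of $T_1\times\dots\times T_4$ that lies on both slices. By \eqref{ll} and lemma \ref{sep}, they have the same push-forward to the common quotient.

To check (ii), suppose that the fixed child has direction $1$; the other cases are identical. Call a child $b$ of direction $2$, $3$ or $4$ \emph{typical} if $y_b$ is defined and, in each of the other two of these directions, it is compatible with $y_c$ for at least three quarters of the children $c$. For each pair of these directions, compatibility fails with probability at most $6\cdot10^{-3}$. By Markov's inequality, at least $95\%$ of the children in each of the three directions are typical.

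Let $b$ and $c$ be typical, in different directions, and let $l$ be the third direction. Both $y_b$ and $y_c$ are compatible with $y_{(l,a)}$ for at least $|T_l|/2\ge e_l$ values of $a$. Their difference in $V_{bc}$ has degree less than $e_l$ in $x_l$ and vanishes at these values. So $y_b$ and $y_c$ are compatible.

Choose $e_2$ typical children $(2,a)$. By interpolation there is a polynomial $\tilde f$ whose restriction to $x_2=a$ is the constant term of the jet $y_{(2,a)}$ for each of them. If $c$ is typical in direction $3$ or $4$, then $\pi_c\tilde f-y_c$ vanishes at these $e_2$ values of $x_2$, so it is zero. If $b$ is typical in direction $2$, then $\pi_b\tilde f-y_b$ vanishes at all the typical values of $x_3$, so it is zero too. Since $\frac34\cdot0.95>\frac23$, condition (ii) holds.

Lemma \ref{glue} now gives $F\in\Z[V_\nu]$ of weight at most $3S$. It remains to treat a child $(4,a)$ with $a\notin T_4$. Its links with the children of direction $1$ show that its function and the push-forward of $F$ agree on the jets at every point of $T_1\times T_2\times T_3$. They are equal by \eqref{ll} and lemma \ref{sep}.

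\medskip\noindent\textbf{Step 5: proof of (b).} Suppose that the push-forward of $E$ to a node is non-zero. A child where it vanishes causes a loss of at least half its support. By \eqref{ll}, such children form a proportion at most $8s^2/\Lambda$ of each direction.

Children of the same direction have the same degree bounds. So, by \eqref{Bi}, the numbers of leaves below them differ by a factor at most $J^J$. The children where the push-forward vanishes therefore account for a proportion at most $8s^2J^J/\Lambda$ of the leaves below the node. Summing over the depths gives at most $8s^2J^{J+1}/\Lambda<0.01$.

\medskip\noindent\textbf{Step 6: proof of (c).} Name a node by its path from the root. Name a link by its node, its point $z$ and its pair of directions. Write the elements of $\mu_{d^2}$ as powers of a fixed generator. From a path we can compute the degree bounds and the coset representatives of all the marked sets along it, by arithmetic on the exponents. This also tests whether the path leads to a leaf.

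A leaf has dimension at most $s^{J+6}$ and at most $(J\Lambda s^2)^3$ marked points. For each of these points, go up the path to find the at most $J$ marked points that it carries. Each of them gives an end of at most three links. The corresponding jets are computed from $y$ by the substitutions $x_4=x_1^e$ in truncated polynomial rings.

All this takes time polynomial in $s^J\Lambda$. So it is done by a circuit of the stated size.
\end{proof}

\subsection{Replacing a large table by a few small ones}

\begin{prop}\label{compress}
For $h\ge2$ there is an integer $M=M(h)\le\exp(O(\log^4h))$ with the following property. Let $\phi_1,\dots,\phi_m$ be linear maps on $X=\F_2^h$ of rank at most $k$, where $m\ge1$. Then there is a random list $\mathcal T$ of at most $mM$ linear maps on $X$, containing the $\phi_i$ and with images of size at most $2^kM$, such that:
\begin{enumerate}
\item[(a)] For every outcome, the following holds. If $MS\le2^k$, and $G\in\Z[X]$ satisfies $\|\tau_*G\|_0\le S$ for all $\tau\in\mathcal T$, then there is $F\in\Z[X]$ of weight at most $MS$ with $\tau_*F=\tau_*G$ for all $\tau\in\mathcal T$.
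\item[(b)] For every non-zero $u\in X$,
\[
\E\,\#\{\tau\in\mathcal T:\tau(u)=0\}\le M\big(\#\{i:\phi_i(u)=0\}+m2^{-k}\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gamma=\Gamma(h)$ and $D:=2^\Gamma$. By a \emph{system} we mean a graph whose vertices are labelled by subspaces $T\subset X$. An edge $\{T,T'\}$ is labelled by $T+T'$. A \emph{solution} is a family $F_T\in\Z[X/T]$ such that, for each edge, $F_T$ and $F_{T'}$ have the same push-forward to $X/(T+T')$. The push-forwards of any $G\in\Z[X]$ form a solution.

We start from the star with centre $\{0\}$ and outer vertices $\ker\phi_i$, and we set $r=h$.

\medskip\noindent\textbf{Step 1: one round.} Suppose that all vertices have codimension at most $k+r$, where $r\ge5\Gamma$. Put $\kappa:=\lfloor r/5\rfloor\ge\Gamma$. Call a subspace \emph{deep} if its codimension exceeds $k+r-\kappa$; note that $k+r-\kappa\ge k+4\kappa$. We build a system with no deep vertex. The vertices that are not deep are kept.

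Let $T$ be a deep vertex. Lemma \ref{cond}, applied to $X/T$, gives subspaces $K_1,\dots,K_D\supset T$ with $\dim K_a/T=\kappa$ such that $X/T\to X/K_a$ is $(2^{k+2\kappa},\varepsilon_0)$-lossless. We move them all by one uniformly random automorphism of $X/T$, which preserves this property. We replace $T$ by the vertices $K_a$ and join them pairwise.

Let $\{T,T'\}$ be an edge, and put $W:=T+T'$. If $W$ is deep, lemma \ref{cond} gives $D$ subspaces $W_\alpha\supset W$ of codimension $k+r-\kappa$ such that $X/W\to X/W_\alpha$ is $(2^k,\varepsilon_0)$-lossless. We move them by a random automorphism of $X/W$. If $W$ is not deep, we take $W$ as the only $W_\alpha$. All the random automorphisms are independent.

For each $\alpha$ we define a vertex $Q$ with $T\subset Q\subset W_\alpha$. If $T$ is not deep, $Q$ is the vertex $T$. Otherwise $Q$ is a new vertex, chosen in terms of $T$ and $W_\alpha$ only, with
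\[
\dim Q/T=\min(\kappa,\dim W_\alpha/T),
\]
and we join it to all the vertices $K_a$ of $T$. In both cases $Q$ is not deep. We define $Q'$ from $T'$ in the same way. The old edge is replaced by the edges $\{Q,Q'\}$, one for each $\alpha$.

Each old vertex or edge gives rise to at most $5D^2$ vertices and edges of the new system.

\medskip\noindent\textbf{Step 2: lifting solutions.} Consider a solution of the new system with weights at most $S$, where $6S\le2^k$. We claim that it is the push-forward of a solution of the old system with weights at most $3S$.

Let $T$ be deep, and let $R\supset T$ satisfy $\dim R/T\le2\kappa$. We first show that
\begin{equation}\label{inh}
\begin{gathered}
X/R\to X/(R+K_a)\ \text{ is $(2^k,\varepsilon_0)$-lossless},\\
\Pr\nolimits_a[R\cap K_a\ne T]\le2\varepsilon_0.
\end{gathered}
\end{equation}
Let $Y\subset X/R$ have size at most $2^k$. Its preimage in $X/T$ has size $|R/T|\,|Y|\le2^{k+2\kappa}$. The loss of this preimage in $X/K_a$ is at least $|R/T|$ times the loss of $Y$ in $X/(R+K_a)$. This gives the first assertion. For the second, note that the set $R/T$ has loss at least $|R/T|/2$ when $R\cap K_a\ne T$.

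We apply lemma \ref{glue} in $X/T$, with $a,b,c$ independent and uniform. Condition (i) follows from \eqref{inh} with $R=K_a$ and then $R=K_a+K_b$.

For (ii), \eqref{inh} shows that for fixed $a$ the sum of $K_a/T$, $K_b/T$ and $K_c/T$ is direct with probability at least $1-4\varepsilon_0$. So we can fix $b$ such that, for at least two thirds of the $c$, this sum is direct and $y_a,y_b,y_c$ are pairwise compatible. Let $x\in X/T$ be a common lift of $y_a$ and $y_b$. For such a $c$, let $x'$ be a common lift of $y_a$ and $y_c$. Then $x-x'$ lies in both $K_a/T$ and $(K_b+K_c)/T$. So $x=x'$, which proves (ii).

We obtain $F_T\in\Z[X/T]$ of weight at most $3S$ that pushes forward to every $F_{K_a}$. Let $Q$ be a new vertex joined to the $K_a$. The difference between $F_Q$ and the push-forward of $F_T$ vanishes in every $X/(Q+K_a)$. It is zero by \eqref{inh} and lemma \ref{sep}.

Finally, take an old edge $\{T,T'\}$. Since $Q+Q'\subset W_\alpha$, the functions $F_T$ and $F_{T'}$ agree in every $X/W_\alpha$. Their difference in $X/W$ has weight at most $6S$, so it is zero by lemma \ref{sep}. This proves the claim.

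\medskip\noindent\textbf{Step 3: labels containing $u$.} Suppose that the label of an old vertex or edge does not contain $u$. We claim that each new label arising from it contains $u$ with probability at most $2^{1-k}$.

For a deep vertex $T$, each of $K_a/T$ and $(K_a+K_b)/T$ is a uniformly random subspace of $X/T$ of some fixed codimension at least $k$. This gives the bound $2^{-k}$.

For an edge, we have $u\in W_\alpha$ with probability at most $2^{-k}$. Suppose that $u\notin W_\alpha$. Then $u$ lies in none of $Q$, $Q'$ and $Q+Q'$. For the labels $Q+K_a$, note that $u+Q$ consists of at most $2^\kappa$ non-zero classes modulo $T$. Each of them lies in $K_a/T$ with probability at most $2^{-k-3\kappa}$. The same holds on the side of $T'$, and the claim follows.

\medskip\noindent\textbf{Step 4: iteration.} Each round replaces $r$ by $r-\kappa\le0.9r$. After $j=O(\log h)$ rounds we have $r<5\Gamma$. Let $\mathcal T$ consist of the projections $X\to X/T$ for the final vertices $T$. The vertices $\ker\phi_i$ are never deep, so they survive, and for them we use the maps $\phi_i$.

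There are at most $3m(5D^2)^j$ vertices and edges, and the images have size at most $2^{k+5\Gamma}$. Applying step 2 repeatedly gives $F$ of weight at most $3^jS$, provided that $6\cdot3^jS\le2^k$. By step 3, the expected number of final labels containing $u$ is at most
\[
(5D^2)^j\big(2\,\#\{i:\phi_i(u)=0\}+6jm2^{-k}\big).
\]
So a suitable $M\le\exp(O(\log^4h))$ satisfies all the requirements.
\end{proof}

\subsection{Construction of the set $\Omega$}

\begin{proof}[Proof of theorem \ref{thmA}]
Let $N$ be a large power of $8$. We use the notation of proposition \ref{cut}, and put $I:=|\mathcal I|$. We call a positive quantity \emph{small} if it is at most $\exp(O((\log\log N)^8))$.

\medskip\noindent\textbf{Step 1: rows.} Take the circuit of proposition \ref{cut}(c), with gates of fan-in at most $2$. We arrange its list of outputs as a fixed number of pairs $(g_j,\sigma_j)$. Here $\sigma_j\in\{0,\pm1\}$ is the sign, written with two bits, and $g_j$ encodes the name of the link and the value. In an unused position we set $\sigma_j=0$ and let $g_j$ encode the leaf. Distinct leaves then never have the same pair $(g_j,\sigma_j)$.

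Let $h$ be the number of wires. Adding constant wires if necessary, we have
\[
(\log N)^2\le h\le\exp(O((\log\log N)^2)).
\]
For $y\in V_\nu$, the \emph{row} $\rho(\nu,y)\in X:=\F_2^h$ is the list of the values of all the wires on the input $(\nu,y)$. An element of $X$ is a row if and only if it satisfies a list of at most $h+1$ conditions, each on at most three coordinates: every gate is correct and the input is accepted. The $g_j$ and $\sigma_j$ are coordinate projections of $X$. We pad $g_j$ with zeros, so that it takes values in $X$.

For $x\in V$, put
\[
G_x:=\sum_{\nu\in\mathcal I}\delta_{\rho(\nu,\pi_\nu x)}\in\Z[X].
\]
For $F\in\Z[X]$, put
\[
\partial F:=\sum_j\sum_{\rho\in X}F(\rho)\,\sigma_j(\rho)\,\delta_{g_j(\rho)},
\]
where the fourth value of the two sign bits is read as $0$. A function $F$ supported on rows is the same thing as a family $F_\nu\in\Z[V_\nu]$. This family is balanced if and only if $\partial F=0$. In particular $\partial G_x=0$.

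\medskip\noindent\textbf{Step 2: tables.} Put $\Gamma:=\Gamma(h)$, $D:=2^\Gamma$, $M:=M(h)$, $m:=4Dh$ and $S:=22DmMI$. Let $k$ be the least integer such that
\begin{equation}\label{k}
2^{k-3-\Gamma}\ge hMS\qquad\text{and}\qquad 9mMI^2\,2^{-k}\le\frac N{10h}.
\end{equation}
The quantities $D$, $M$, $m$, $I/N$, $S/N$ and $2^k/N$ are small. So for large $N$ we have $k\le h$ and $MS\le N^2$.

Lemma \ref{cond} gives an $(hMS,\varepsilon_0)$-lossless list of $D$ surjective linear maps $\theta:X\to\F_2^{k-3}$. We compose them with a uniformly random automorphism of $X$. For each $\theta$ we consider the following maps:
\begin{itemize}
\item the map $\theta$ itself;
\item for each condition defining the rows, the map that sends $\rho$ to $\theta(\rho)$ together with the coordinates involved in that condition;
\item for each $j$, the map $\rho\mapsto(\theta(g_j\rho),\sigma_j\rho)$.
\end{itemize}
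These are at most $m$ linear maps of rank at most $k$. Let $\mathcal T$ be the list that proposition \ref{compress} associates with them.

Let $\Theta$ consist of $\mathcal T$ and of $10mM$ further copies of each $\theta$, and put $t:=|\Theta|$. The copies make up at least $10/11$ of $\Theta$. Also $t\le11DmM$, so $2tI\le S$. Define
\[
\Phi:\Z[X]\longrightarrow\bigoplus_{\tau\in\Theta}\Z[\tau(X)]=\Z^{n_0},\qquad G\longmapsto(\tau_*G)_{\tau\in\Theta}.
\]
We have $n_0\le t2^kM$, so $n_0/N$ is small.

\medskip\noindent\textbf{Step 3: the lower bound on the weight.} Let $G=\sum_xc_xG_x$ with $c_x\in\Z$ and $\sum_x c_x=0$. We claim that, for every outcome of the random choices,
\begin{equation}\label{wt}
\Phi(G)\ne0\quad\Longrightarrow\quad\|\Phi(G)\|_0>\tfrac32\,tI.
\end{equation}
We may assume that $\|\Phi(G)\|_0\le S$. Proposition \ref{compress}(a) then gives $F$ of weight at most $MS$ with $\Phi(F)=\Phi(G)$. This $F$ is non-zero and its values sum to zero.

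We first show that $F$ is supported on rows. Fix one of the conditions and a value of its coordinates that violates it. Let $F'$ be the restriction of $F$ to the elements of $X$ with that value. The corresponding restriction of $G$ is zero. The maps of the second kind therefore give $\theta_*F'=0$ for all $\theta$. So $F'=0$ by lemma \ref{sep}.

Next, the maps of the third kind give $\theta_*\partial F=\theta_*\partial G=0$ for all $\theta$. Since $\|\partial F\|_0\le hMS$, lemma \ref{sep} gives $\partial F=0$.

Thus $F$ is a balanced family. By proposition \ref{cut}(a), we have $F_\nu=\pi_{\nu*}E$ for some non-zero $E$ of weight at most $N^3$. All the $F_\nu$ have the same sum of values, which must be zero. By proposition \ref{cut}(b), at least $0.99I$ of them are non-zero, and each of these has weight at least $2$. So $\|F\|_0\ge1.98I$. Applying lemma \ref{sep} to the copies of the maps $\theta$, we get
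\[
\|\Phi(G)\|_0=\|\Phi(F)\|_0\ge\tfrac{10}{11}\,t\cdot(1-2\varepsilon_0)\cdot1.98I>\tfrac32\,tI.
\]
This proves \eqref{wt}.

The map $x\mapsto\Phi(G_x)$ is also injective. Indeed, if $x\ne x'$, then $G_x-G_{x'}$ is non-zero by proposition \ref{cut}(b). It has weight at most $2I$, so lemma \ref{sep} applies.

\medskip\noindent\textbf{Step 4: removing the collisions.} Call a row in the support of $G_x$ \emph{crowded} if some $\tau\in\mathcal T$ takes the same value on it as on another row in that support.

Let $u$ be the difference of two distinct rows in the support. They belong to distinct leaves, so $(g_ju,\sigma_ju)\ne0$ for every $j$. Each of the maps listed in step 2 therefore vanishes on $u$ with probability at most $2^{3-k}$. By proposition \ref{compress}(b), some $\tau\in\mathcal T$ vanishes on $u$ with probability at most $9mM2^{-k}$. By \eqref{k}, the expected number of crowded rows of $G_x$ is at most $N/(10h)$.

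Fix the random choices so that this bound holds on average over $x\in V$. Then at least half of the $x$ have at most $N/(5h)$ crowded rows. The number of subsets of $X$ of at most this size is at most $(2^h+1)^{N/(5h)}\le2^{2N/5}$. Since $|V|\ge2^N$, there is a set $V'\subset V$ with $|V'|\ge2^{N/2}$ whose elements all have the same set $Z$ of crowded rows. Let $1_Z$ be its indicator function, and define
\[
\Omega:=\{\Phi(G_x-1_Z):x\in V'\}.
\]

By step 3, $|\Omega|=|V'|\ge2^{N/2}$. Every $\tau\in\Theta$ is injective on the rows that remain. So the elements of $\Omega$ have coordinates in $\{0,1\}$ and weight
\[
w:=t\,(I-|Z|)\le tI.
\]
We have $w\ge1$ because $|\Omega|>1$. In a combination whose coefficients sum to zero, the term $1_Z$ cancels. So \eqref{wt} gives property (2) of the theorem.

\medskip\noindent\textbf{Step 5: all dimensions.} We have $n_0\le N\exp(C_0(\log\log N)^8)$ for an absolute constant $C_0$. Given a large $n$, let $N$ be the largest power of $8$ not exceeding $n/\exp(C_0(\log\log n)^8)$. Then $n_0\le n$, and we pad the vectors with zeros. Property (1) holds with $C=C_0+1$.
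\end{proof}

\section{Proof of corollary A}\label{secCor}

\subsection{The lattice and its shortest vectors}

\begin{proof}[Proof of corollary \ref{corA}]
Let $\Omega$ and $w$ be as in theorem \ref{thmA}, and let $L'\subset\Z^n$ be the group generated by $\Omega$. Take a non-zero vector $u=\sum_vc_vv$ in $L'$, and put $c:=\sum_v c_v$.

If $c=0$, then $\|u\|_1\ge\|u\|_0>3w/2$. If $c\ne0$, the coordinates of $u$ sum to $cw$, so $\|u\|_1\ge w$. Since the coordinates are integers, in both cases
\[
\|u\|_q^q\ge\|u\|_1\ge w\qquad(1\le q<\infty).
\]
Equality holds for every element of $\Omega$.

It remains to reach full rank. The group $\Z^n/L'$ is finitely generated, so each of its non-zero elements has non-zero image in some finite quotient. There are only finitely many $u\in\Z^n$ with $0<\|u\|_1<w$, and none of them lies in $L'$. So there is a subgroup $L\supset L'$ of finite index in $\Z^n$ that contains none of them. The elements of $\Omega$ are shortest vectors of $L$ for every $\ell_q$ with $1\le q<\infty$.
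\end{proof}

\begin{rmk}
Let $L_0$ be generated by the differences of elements of $\Omega$, and fix $v\in\Omega$. The Euclidean ball of radius $\sqrt w$ centred at $-v$ contains at least $|\Omega|$ points of $L_0$. Its radius is less than $\sqrt{2/3}$ times the length of a shortest vector of $L_0$. So theorem \ref{thmA} also gives locally dense lattices, of the kind discussed in \cite{BHLS}, with the same number of close vectors.
\end{rmk}

\subsection{Discussion of the sharpness of the lower bound}

By the upper bound of \cite{KL}, the estimate for $\log\tau_n$ in corollary \ref{corA} is sharp up to the factor $\exp(C(\log\log n)^8)$. We have not optimized the exponent $8$. It comes from the bound $\log h=O((\log\log N)^2)$ for the length of a row and the bound $\log M=O(\log^4h)$ in proposition \ref{compress}. A shorter list in lemma \ref{cond} would lower it.

Each of the two recursions has at least a constant times $\log\log N$ rounds, and every round enlarges the construction by at least a constant factor. So tuning the parameters cannot remove the loss altogether. An exponential lower bound for $\tau_n$ would need a further idea.

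\end{document}
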